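# Real rank zero does not imply cancellation, comparison or dichotomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every separable unital C\*-algebra $A$ embeds in a separable C\*-algebra $B$ of real rank zero in such a way that no new equivalences or subequivalences arise between projections over $A$. If $A$ is simple, then $B$ can be taken simple. It follows that real rank zero does not imply weak cancellation, and that the separativity problem has a negative answer for C\*-algebras of real rank zero and for exchange rings. We also obtain simple C\*-algebras of real rank zero that are finite but not stably finite, that have any prescribed stable rank, that have stable rank one without strict comparison, and that are not $K_1$-surjective.

## 1. Introduction

A unital C\*-algebra has *real rank zero* if its invertible self-adjoint elements are dense in its self-adjoint elements [BP1]. It is *separative* if

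$$p\oplus p\sim p\oplus q\sim q\oplus q\quad\Longrightarrow\quad p\sim q$$

for projections in its matrix algebras. This is the stable form of Brown and Pedersen's *weak cancellation*, which asks that projections generating the same ideal $I$ and having the same class in $K_0(I)$ be equivalent.

### Previous results

Brown and Pedersen [BP2] proved that an *extremally rich* C\*-algebra of real rank zero has weak cancellation, $K_1$-surjectivity and good index theory. Their paper ends by noting that it is unknown whether real rank zero alone implies weak cancellation.

This is the C\*-algebraic case of the separativity problem of Ara, Goodearl, O'Meara and Pardo [AGOP]. They showed that the unital C\*-algebras of real rank zero are exactly those that are exchange rings. They also showed that a separative exchange ring has stable rank $1$, $2$ or $\infty$, and that a simple separative C\*-algebra of real rank zero is purely infinite or has stable rank one.

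Lin [Li, Lemma 2.2] proved that $U(B)/U_0(B)\to K_1(B)$ is injective when $B$ has real rank zero. Zhang conjectured that it is bijective, and this was proved for separative $B$ in [AGOR].

Without the real rank zero hypothesis, simple C\*-algebras can behave badly. Villadsen constructed examples with perforation [V1], with higher stable rank [V2], and without $K_1$-surjectivity [V3]. Rørdam constructed one with a finite and an infinite projection [R1]. None of these phenomena was known for simple algebras of real rank zero; see [R2] and [STW, Problems XXIX and XXX].

Wehrung [We] showed that the refinement property of the monoid of projection classes, which real rank zero implies, does not by itself force cancellation or comparison. The separativity, strict comparison and dichotomy problems for real rank zero are all recorded as open in the September 2026 monograph [ABCPV].

### New results

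Write $\operatorname{sr}$ for stable rank.

**Theorem A.** *Every separable unital C\*-algebra $A$ is a unital subalgebra of a separable C\*-algebra $B$ of real rank zero with the following properties.*

1. *Projections over $A$ that are equivalent over $B$ are equivalent over $A$. The same holds for Cuntz subequivalence of positive matrices. Finite projections over $A$ remain finite over $B$.*
2. *$\operatorname{sr}(B)\ge\operatorname{sr}(A)$.*
3. *The map $K_1(A)\to K_1(B)$ is injective. A class in $K_1(A)$ whose image is represented by a unitary of $B$ is represented by a unitary of $A$.*
4. *If $A$ is simple, then $B$ is simple.*

**Theorem B.** *Let $A$ be simple, separable, unital and stably finite, and let $n$ be an integer with $1\le n\le\operatorname{sr}(A)$. Then $A$ is a unital subalgebra of a simple, separable, stably finite C\*-algebra $B$ of real rank zero and stable rank exactly $n$, such that $K_0(A)\to K_0(B)$ is an order embedding.*

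These theorems answer the problems above in the negative.

**Corollary C.** *Real rank zero implies neither weak cancellation nor good index theory. There is a non-separative exchange ring.*

**Corollary D.** *For each of the following properties, there is a simple separable unital C\*-algebra $B$ of real rank zero with that property.*

- (a) *$B$ is finite and $M_2(B)$ is infinite. Thus $B$ is neither stably finite nor purely infinite, and it is not separative.*
- (b) *$B$ is stably finite and has any prescribed stable rank in $\{2,3,\dots,\infty\}$.*
- (c) *$B$ has stable rank one and $K_0(B)$ is not weakly unperforated. Thus $B$ fails strict comparison of projections.*
- (d) *The map $U(B)\to K_1(B)$ is not surjective.*

So of the four properties studied in [BP2], only $K_1$-injectivity follows from real rank zero.

We do not claim that our algebras are nuclear or exact. We also do not settle separativity for von Neumann regular rings, or for extremally rich C\*-algebras [BP2, Question 7.3.1].

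### Method

We adjoin spectral projections freely, one at a time, in the spirit of Bergman's universal ring constructions [Be]. The main step, Theorem 4.1, deforms any left invertible matrix over the enlarged algebra to one over the original algebra.

To prove it, we linearize by Higman's trick [Hi]. We then certify left invertibility by a *scalar* quadratic form, using a convexity argument of the kind known in control theory as the S-procedure [MT]. Gaussian elimination on that form tells us how to replace each occurrence of the new projection by an element of the original algebra.

Corollary C needs only Sections 2–4 and the short arguments in Sections 7 and 8. Section 5 controls stable rank, and Section 6 gives simplicity.

## 2. Conservative inclusions

Apart from ideals and hereditary subalgebras, all C\*-algebras, inclusions and representations are unital and nonzero. Matrices may be rectangular, and $1_m$ is the unit of $M_m(A)$. We suppress representations from the notation. Inner products are linear in the first variable. The symbol $\precsim$ denotes Cuntz subequivalence, which for projections is Murray–von Neumann subequivalence.

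Let $p,q$ be projections over $A$, and let $w=qwp$. We call $p$ the *source* and $q$ the *target* of $w$. We say that $w$ is *left invertible* if $w^*w\ge\varepsilon p$ for some $\varepsilon>0$. We say that it is *invertible* if also $ww^*\ge\varepsilon q$ for some $\varepsilon>0$. Neither property changes on passing to a larger algebra. We use two standard facts.

**(F1)** Every state on $pM_l(A)p$ is given by a unit vector in $pH^l$, for some representation of $A$ on a Hilbert space $H$. Hence $w$ is left invertible if and only if it is injective on the range of $p$ in every representation.

**(F2)** The left invertible matrices with given source and target form an open set. On this set the range projection $w(w^*w)^{-1}w^*\le q$ is continuous. So the invertible matrices form a relatively open and closed subset.

An *affine family* over $A$, with source $p$ and target $q$, is an expression

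$$w(X)=w_0+cXb,$$

where $w_0=qw_0p$, $c=qc$ and $b=bp$ are matrices over $A$. A matrix $X$ over an algebra $B\supseteq A$ is a *solution* if $w(X)$ is left invertible. For example, $qXp$ has a solution over $B$ exactly when $p\precsim q$ over $B$.

**Definition 2.1.** An inclusion $A\subseteq B$ is *conservative* if the following hold.

- **(C1)** If an affine family over $A$ has a solution $X$ over $B$, then it has a solution $X'$ over $A$ such that $w(X')$ is invertible if and only if $w(X)$ is.
- **(C2)** Statement 3 of Theorem A holds.

For an integer $n\ge1$, the inclusion is *$n$-conservative* if the following hold.

- **(S1)** If an affine family over $A$ with target $1_m$, where $1\le m<n$, has a solution over $B$, then it has one over $A$.
- **(S2)** If projections $p,q$ over $A$ satisfy $p\precsim q$ over $B$, then $p\oplus1_k\precsim q\oplus1_k$ over $A$ for some $k$.

A conservative inclusion is $n$-conservative for every $n$.

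**Lemma 2.2.** *The following statements hold for conservative inclusions, and also for $n$-conservative inclusions.*

1. *A composite of such inclusions has the property.*
2. *If $A\subseteq B\subseteq C$ and $A\subseteq C$ has the property, then so does $A\subseteq B$.*
3. *If each $A\subseteq B_k$ has the property and the $B_k$ increase, then so does $A\subseteq\overline{\bigcup B_k}$.*
4. *If each $A\subseteq B_k$ has the property, then so does the diagonal inclusion $A\subseteq\prod B_k/\bigoplus B_k$.*

*Proof.* Statements 1 and 2 are immediate. For 3, approximate solutions and unitaries at a finite stage, and use (F2) and continuity of $K_1$.

For 4, lift a solution $X$ to a bounded sequence $(X_k)$. For large $k$ the matrices $w(X_k)$ are left invertible with a uniform bound, and their range projections represent that of $w(X)$. Thus $w(X)$ is invertible exactly when $w(X_k)$ is invertible for all large $k$. This gives (C1), (S1) and (S2).

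For (C2), let $u$ be a unitary matrix over $A$ with the same $K_1$-class as a unitary $v$ of the quotient. After adding identity blocks, $uv^*$ is a finite product of exponentials. Lift $v$ to a sequence of unitaries $(v_k)$, and lift the exponents. Then $[u]=[v_k]$ in $K_1(B_k)$ for large $k$. This gives the second assertion of (C2), and taking $v=v_k=1$ gives the first. ∎

## 3. Linearization and separation

Suppose that $B$ is generated by $A$ and the entries of a set $\mathcal G\subseteq M_n(B)$ that is closed under adjoints. Let $w(X)=w_0+cXb$ be an affine family over $A$ with source $p\in M_l(A)$, and let $X$ be a solution over $B$.

After an arbitrarily small perturbation, which is harmless by (F2), $X$ is the sum of a matrix $X_0$ over $A$ and finitely many monomials

$$a_0G_1a_1\cdots G_ka_k,$$

where $G_i\in\mathcal G$ and the $a_i$ are matrices over $A$. Therefore

$$X=X_0+\gamma(1-\Delta\alpha)^{-1}\Delta\beta,\qquad \Delta=\operatorname{diag}(\Delta_1,\dots,\Delta_N),\quad\Delta_i\in\mathcal G. \tag{1}$$

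Here $N\ge1$, the matrices $\alpha,\beta,\gamma$ are over $A$, and $\alpha$ is strictly upper triangular in $n\times n$ blocks. For a single monomial, take $\Delta_i=G_i$, $\gamma=(a_0,0,\dots,0)$ and $\alpha_{i,i+1}=a_i$, and let $\beta$ have last block $a_k$ and all other blocks zero. For a sum, take the direct sum of the $\alpha$'s and of the $\Delta$'s, and concatenate the $\beta$'s and the $\gamma$'s.

Given a representation of $A$ on $H$, a *configuration* is a vector

$$\kappa=(\xi,y)\in pH^l\oplus(H^n)^N.$$

To it we attach the vectors

$$x=\beta b\xi+\alpha y,\qquad \omega=w(X_0)\xi+c\gamma y.$$

These formulas involve only $A$. From (1) we get:

**(L1)** If the representation extends to $B$ and $y=\Delta x$, then $y=(1-\Delta\alpha)^{-1}\Delta\beta b\xi$ and $\omega=w(X)\xi$. If moreover $\omega=0$, then $\kappa=0$.

Call an expression *prior to $y_i$* if it is a linear combination of $b\xi$ and the $y_j$ with $j>i$, with fixed matrices as coefficients. Since $\alpha$ is strictly upper triangular, $x_j$ is prior to $y_i$ whenever $j\ge i$. A system of $N$ equations is *triangular* if its $i$-th equation sets $y_i$ equal to an expression prior to $y_i$. Back substitution gives:

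**(L2)** A triangular system is equivalent to $y=Yb\xi$, where $Y$ is a polynomial in its coefficients. For configurations satisfying the system, $\omega=w(X_0+\gamma Y)\xi$.

**Lemma 3.1.** *Let $\Lambda$ be a matrix over $A$ acting on configurations. Let $\Gamma_S(\kappa)$ be quadratic forms, given by self-adjoint matrices over $A$, that depend linearly on $S$ in a finite-dimensional real vector space $\mathcal S$. Suppose that in every representation of $A$,*

$$\Lambda\kappa=0\ \text{ and }\ \Gamma_S(\kappa)=0\text{ for all }S\quad\Longrightarrow\quad\kappa=0.$$

*Then there are $\mu>0$ and a nonempty open set of $S\in\mathcal S$ for which*

$$\|\kappa\|^2+\Gamma_S(\kappa)\le\mu\|\Lambda\kappa\|^2$$

*for all configurations in all representations of $A$.*

*Proof.* Consider the points

$$\big(\|\Lambda\kappa\|^2,\ S\mapsto\Gamma_S(\kappa)\big)\in\mathbb R\oplus\mathcal S^*,$$

as $\kappa$ ranges over unit configurations in all representations. By (F1), they form the image of the state space of the corner defined by $p\oplus1_{nN}$ under a continuous affine map. This image is compact and convex, and by hypothesis it misses $0$. Hence there are $\mu\in\mathbb R$ and $S_0\in\mathcal S$ with

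$$\mu\|\Lambda\kappa\|^2-\Gamma_{S_0}(\kappa)\ge2\|\kappa\|^2$$

for all $\kappa$. We may increase $\mu$ to make it positive. Every $S$ close enough to $S_0$ then works. ∎

## 4. Adjoining a spectral projection

Let $h=h_+-h_-$ be a self-adjoint element of $A$. Let $A[h]$ be the universal C\*-algebra generated by $A$ and a projection $P$ with

$$Ph_+=h_+,\qquad Ph_-=0.$$

Equivalently, the self-adjoint unitary $U=2P-1$ satisfies $U|h|=h$. Every representation of $A$ extends to $A[h]$, by taking $P$ to be the support projection of $h_+$. Thus $A\subseteq A[h]$. For each $\delta>0$, the element

$$h+\delta U=U(|h|+\delta)$$

is self-adjoint and invertible.

**Theorem 4.1.** *Let $X$ be a solution over $A[h]$ of an affine family over $A$. Then there is a solution $X'$ over $A$ such that $w(X)$ and $w(X')$ are joined by a path of left invertible matrices over $A[h]$.*

*Proof.* Use Section 3 with $n=1$ and $\mathcal G=\{P\}$. For a configuration, put $u=y$ and $v=x-y$.

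*Step 1: a scalar certificate.* Suppose that, in some representation of $A$ on $H$,

$$\omega=0,\qquad h_-u_i=0,\qquad h_+v_j=0,\qquad\langle u_i,v_j\rangle=0\qquad\text{for all }i,j.$$

Let $P$ act as the projection onto the closed span of $h_+H$ and $u_1,\dots,u_N$. This subspace is orthogonal to $h_-H$ and to every $v_j$. We have therefore extended the representation to $A[h]$, and $Px_i=P(u_i+v_i)=y_i$. By (L1), $\kappa=0$.

Apply Lemma 3.1 with $\Lambda\kappa=(\omega,h_-u,h_+v)$ and $\Gamma_S(\kappa)=\operatorname{Re}\langle Su,v\rangle$, for $S\in M_N(\mathbb C)$. It gives

$$\|\kappa\|^2+\operatorname{Re}\langle Su,v\rangle\le\mu\big(\|\omega\|^2+\|h_-u\|^2+\|h_+v\|^2\big)$$

for a nonempty open set of scalar matrices $S$.

*Step 2: Gaussian elimination.* Choose such an $S$ with all leading principal minors nonzero. Then $S=L_2^*DL_1$, where $L_1,L_2$ are upper triangular scalar matrices with diagonal entries $1$, and $D=\operatorname{diag}(D_1,\dots,D_N)$. Put $\tilde u=L_1u$ and $\tilde v=L_2v$. Scalar matrices commute with $h_\pm$, so after increasing $\mu$ we have

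$$\|\kappa\|^2+\sum_i\operatorname{Re}\big(D_i\langle\tilde u_i,\tilde v_i\rangle\big)\le\mu\big(\|\omega\|^2+\|h_-\tilde u\|^2+\|h_+\tilde v\|^2\big). \tag{2}$$

Since $u_i+v_i=x_i$, the shape of $L_1$ and $L_2$ shows that

$$\tilde u_i-y_i\quad\text{and}\quad\tilde u_i+\tilde v_i\quad\text{are prior to }y_i. \tag{3}$$

Choose $C$ such that $\|\tilde u+\tilde v\|\le C\|\kappa\|$ in all representations. Then choose $\delta>0$ with $4\mu\delta^2C^2\le\frac12$.

*Step 3: replacing the projection.* For each $i$, choose $\lambda_i\in\{\sqrt{-1},-\sqrt{-1}\}$ with $\operatorname{Re}(D_i\lambda_i)\ge0$. Define

$$f_i(s)=\frac{\lambda_is}{\lambda_is+1-s},\qquad0\le s\le1.$$

The denominator has modulus at least $1/\sqrt2$. Also $f_i(0)=0$ and $f_i(1)=1$. Consider the convex set

$$\mathcal T=\{t\in A[h]:\ 0\le t\le1,\ \|h_-t\|\le\delta,\ \|h_+(1-t)\|\le\delta\}.$$

Represent $A[h]$ faithfully on $H$. For $t\in\mathcal T$, impose the equations

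$$\tilde u_i=f_i(t)(\tilde u_i+\tilde v_i),\qquad i=1,\dots,N. \tag{4}$$

By (3), this system is triangular. By (L2), it is equivalent to $y=Y(t)b\xi$. The matrix $Y(t)$ depends continuously on $t$, and it is a matrix over $A$ when $t\in A$. Put $X(t)=X_0+\gamma Y(t)$.

Suppose that (4) holds, and put $\zeta_i=(\lambda_it+1-t)^{-1}(\tilde u_i+\tilde v_i)$. Then $\tilde u_i=\lambda_it\zeta_i$ and $\tilde v_i=(1-t)\zeta_i$. Consequently

$$\operatorname{Re}\big(D_i\langle\tilde u_i,\tilde v_i\rangle\big)=\operatorname{Re}(D_i\lambda_i)\,\langle t(1-t)\zeta_i,\zeta_i\rangle\ge0$$

and

$$\|h_-\tilde u\|^2+\|h_+\tilde v\|^2\le2\delta^2\sum_i\|\zeta_i\|^2\le4\delta^2C^2\|\kappa\|^2.$$

Substituting in (2) gives

$$\|\xi\|^2\le\|\kappa\|^2\le2\mu\|\omega\|^2=2\mu\|w(X(t))\xi\|^2.$$

Since $\xi\in pH^l$ is arbitrary, $w(X(t))$ is left invertible for every $t\in\mathcal T$.

*Step 4: the path.* We have $P\in\mathcal T$ and $f_i(P)=P$. If $y=\Delta x$, then all the $\tilde u_i$ lie in $PH$ and all the $\tilde v_i$ lie in $(1-P)H$, so (4) holds with $t=P$. By (L1) and (L2), $w(X(P))=w(X)$.

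The element $t_0=\min(1,h_+/\delta)$ of $A$ also lies in $\mathcal T$. Take $X'=X(t_0)$. The segment from $P$ to $t_0$ gives the required path. ∎

**Corollary 4.2.** *If $A$ is separable, then $A\subseteq A[h]$ is conservative.*

*Proof.* Property (C1) follows from Theorem 4.1 and (F2). Applied to the family $w(X)=X$, they also show that every unitary of $A[h]$ is homotopic to a unitary of $A$. So for (C2) it remains to prove that $K_1(A)\to K_1(A[h])$ is injective.

By Kumjian [Ku], $A$ is a unital subalgebra of a purely infinite simple C\*-algebra $E$ such that the inclusion induces an isomorphism on $K$-theory. By Zhang [Zh], $E$ has real rank zero. Choose invertible self-adjoint elements $h_k\in E$ converging to $h$, and put $U_k=h_k|h_k|^{-1}$. Then $U_k|h|\to h$, so the map $A\to\ell^\infty(E)/c_0(E)$ factors through $A[h]$. This map is injective on $K_1$, by Lemma 2.2(4) applied to $E\subseteq E$. ∎

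## 5. Adjoining a unitary polar part

In this section $A$ is simple and stably finite. By [Cu, BH], it has a dimension function $d$. This is a function from matrices over $A$ to $[0,\infty)$ such that $d(1)=1$, $d(x\oplus y)=d(x)+d(y)$, and $d(x)\le d(y)$ whenever $x^*x\precsim y^*y$. It follows that

$$d(x)=d(x^*)=d(x^*x),\qquad d(xy)\le\min\{d(x),d(y)\},\qquad d(x+y)\le d(x)+d(y).$$

Moreover, $d$ is additive on orthogonal positive elements. By simplicity, $d(x)>0$ for $x\ne0$.

Fix $z\in M_n(A)$ with $d(z)<1$. Let $A\langle z\rangle$ be the universal C\*-algebra generated by $A$ and the entries of a unitary $n\times n$ matrix $U$ with $U|z|=z$. As before, $z+\delta U$ is invertible for every $\delta>0$.

**Lemma 5.1.** *Let $A$ act on $H$, and let $u_1,\dots,u_N,v_1,\dots,v_N\in H^n$ satisfy*

$$|z|u_i=z^*v_i,\qquad\langle u_i,u_j\rangle=\langle v_i,v_j\rangle\qquad\text{for all }i,j.$$

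*After adding a direct summand, the representation extends to $A\langle z\rangle$ with $Uu_i=v_i$ for all $i$. In particular, $A\subseteq A\langle z\rangle$.*

*Proof.* Since $d(z)<n$, neither $z^*z$ nor $zz^*$ is invertible. So there is a representation $H_0$ in which both $z$ and $z^*$ have nonzero kernel. Add $\aleph$ copies of $H_0$ to $H$, where $\aleph$ is an infinite cardinal that is at least $\dim H$ and $\dim H_0$. On the enlarged space, the map

$$|z|\eta+\sum c_iu_i\longmapsto z\eta+\sum c_iv_i\qquad(c_i\in\mathbb C)$$

preserves inner products. The orthogonal complements of its domain and range both have dimension $\aleph$. It therefore extends to a unitary. ∎

**Proposition 5.2.** *The inclusion $A\subseteq A\langle z\rangle$ is $n$-conservative.*

*Proof.* Take an affine family over $A$, with source $p$ and target $q$, that has a solution over $A\langle z\rangle$. Use Section 3 with $\mathcal G=\{U,U^*\}$, and write $\Delta_i=U^{\varepsilon_i}$ with $\varepsilon_i=\pm1$. Put

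$$(u_i,v_i)=\begin{cases}(x_i,y_i)&\text{if }\varepsilon_i=1,\\ (y_i,x_i)&\text{if }\varepsilon_i=-1.\end{cases}$$

Then $y=\Delta x$ means that $Uu_i=v_i$ for all $i$.

By Lemma 5.1 and (L1), we may apply Lemma 3.1 with

$$\Lambda\kappa=(\omega,\ |z|u-z^*v),\qquad\Gamma_S(\kappa)=\langle Su,u\rangle-\langle Sv,v\rangle,\qquad S=S^*\in M_N(\mathbb C).$$

Choose $S$ with nonzero leading principal minors. Then $S=L^*DL$, where $L$ is upper triangular with diagonal entries $1$, and $D$ is diagonal with nonzero real entries $D_i$. Put $\tilde u=Lu$ and $\tilde v=Lv$. After increasing $\mu$,

$$\|\kappa\|^2+\sum_iD_i\big(\|\tilde u_i\|^2-\|\tilde v_i\|^2\big)\le\mu\Big(\|\omega\|^2+\sum_i\big\||z|\tilde u_i-z^*\tilde v_i\big\|^2\Big). \tag{5}$$

Given $\delta>0$, call an index $i$ *good* for $\kappa$ if

$$D_i\big(\|\tilde u_i\|^2-\|\tilde v_i\|^2\big)\ge0\quad\text{and}\quad\big\||z|\tilde u_i-z^*\tilde v_i\big\|^2\le\delta^2\big(\|\tilde u_i\|^2+\|\tilde v_i\|^2\big).$$

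By (5), we can fix $\delta$ so small that, in every representation,

$$\omega=0\text{ and all indices are good}\quad\Longrightarrow\quad\kappa=0. \tag{6}$$

The contraction $g=z(|z|+\delta)^{-1}$ satisfies $\||z|-z^*g\|\le\delta$ and $\||z|g^*-z^*\|\le\delta$. Hence $i$ is good whenever the following equation holds:

$$\tilde v_i-g\tilde u_i=0\quad\text{if }D_i>0,\qquad\qquad\tilde u_i-g^*\tilde v_i=0\quad\text{if }D_i<0. \tag{E$_i$}$$

*Proof of (S2).* Send $\kappa$ to the vector consisting of $\omega$ and the left sides of the $N$ equations $(\mathrm E_i)$. This map is given by a matrix over $A$ with source $p\oplus1_{nN}$ and target $q\oplus1_{nN}$. It is left invertible by (6) and (F1). Thus $p\oplus1_{nN}\precsim q\oplus1_{nN}$ over $A$. Applied to the family $qXp$, this gives (S2).

*Proof of (S1).* Now let $q=1_m$ with $m<n$. If $D_i$ has sign $\varepsilon_i$, then $(\mathrm E_i)$ sets $y_i$ equal to an expression prior to $y_i$, with coefficients over $A$. If this holds for all $i$, then (L2), (6) and (F1) give a solution over $A$.

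Suppose instead that $k$ is the least index for which $D_k$ has sign $-\varepsilon_k$. In any representation, and for any $\eta\in H^n$, take

$$\xi=0,\qquad y_j=0\ \ (j>k),\qquad y_k=\eta,$$

and determine $y_{k-1},\dots,y_1$ from $(\mathrm E_{k-1}),\dots,(\mathrm E_1)$. Then $\omega=r\eta$ for a fixed matrix $r\in M_{m,n}(A)$.

The indices below $k$ are good. Since $x_j=0$ for $j\ge k$, we have $\tilde u_j=\tilde v_j=0$ for $j>k$, so these indices are good too. At the index $k$ there are two cases.

- If $\varepsilon_k=1$, then $D_k<0$ and $(\tilde u_k,\tilde v_k)=(0,\eta)$. Put $z^\sharp=z^*$.
- If $\varepsilon_k=-1$, then $D_k>0$ and $(\tilde u_k,\tilde v_k)=(\eta,0)$. Put $z^\sharp=|z|$.

In both cases $k$ is good if $z^\sharp\eta=0$. By (6), the equations $r\eta=0$ and $z^\sharp\eta=0$ force $\eta=0$. So $r^*r+(z^\sharp)^*z^\sharp$ is invertible in $M_n(A)$. This gives

$$n\le d(r)+d(z)<m+1\le n,$$

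a contradiction. ∎

## 6. Simple quotients

Let $A$ be simple, separable and infinite-dimensional. We treat two cases together.

- **Case I.** Here $n=1$, the algebra $F$ is universally generated by $A$ and a self-adjoint unitary $U$, and $Z$ is the set of self-adjoint elements of $A$.
- **Case II.** Here $A$ is stably finite with dimension function $d$, the algebra $F$ is universally generated by $A$ and the entries of an $n\times n$ unitary $U$, and $Z=\{z\in M_n(A):d(z)<1\}$.

For $z\in Z$, let $A_z$ be the quotient of $F$ by the relation $U|z|=z$. Thus $A_z=A[z]$ in Case I and $A_z=A\langle z\rangle$ in Case II. Let $\|\cdot\|_z$ be the corresponding seminorm on $F$.

**Lemma 6.1.** *Let $A$ act on $H$, and let $W\subseteq H$ be a nonzero finite-dimensional subspace. There are positive elements $e_k\in A$ of norm one and linear maps $T_k:W\to Ae_k$ such that*

$$\big\|T_k(\eta)^*aT_k(\zeta)-\langle a\zeta,\eta\rangle e_k^2\big\|\to0\qquad(a\in A,\ \zeta,\eta\in W). \tag{7}$$

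*In Case II we can also arrange that $d(e_k)\to0$.*

*Proof.* Let $\varphi$ be a pure state of $A$, with GNS space $H_\varphi$ and cyclic vector $\xi_\varphi$. This representation is faithful and contains no nonzero compact operators. Apply the matrix form of Glimm's lemma [Da, §II.5] to the compression of $A$ to $W$. It gives isometries $V_k:W\to H_\varphi$ with

$$\langle aV_k\zeta,V_k\eta\rangle\to\langle a\zeta,\eta\rangle.$$

By Kadison transitivity, there are linear maps $t_k:W\to A$ with $t_k(\zeta)\xi_\varphi=V_k\zeta$.

Pure states can be excised [AAP]. So there is a positive $e_k$ of norm one such that

$$\|e_k(s-\varphi(s))e_k\|<1/k \tag{8}$$

for all $s=t_k(\eta)^*a\,t_k(\zeta)$, where $\zeta,\eta$ run through a fixed basis of $W$, and $a$ runs through the first $k$ terms of a fixed dense sequence in $A$ that starts with $1$. Put $T_k(\zeta)=t_k(\zeta)e_k$. The case $a=1$ shows that the maps $T_k$ are uniformly bounded, and (7) follows.

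In Case II, take $0<\theta<1$ and consider the hereditary subalgebra generated by $(e_k-1+\theta)_+$. It is infinite-dimensional, since $A$ is simple, unital and not a matrix algebra. It therefore contains $k$ orthogonal positive elements of norm one. One of them, $e'$, has $d(e')\le1/k$. Since $\|e_ke'-e'\|\le\theta$, the finitely many inequalities (8) hold with $e'$ in place of $e_k$ when $\theta$ is small. Replace $e_k$ by $e'$. ∎

**Lemma 6.2.** *Let $z\in Z$, let $\mathcal F\subseteq F$ be finite, and let $\varepsilon>0$. There is $z'\in Z$ such that*

$$\big|\,\|\pi(f)\|-\|f\|_z\,\big|<\varepsilon$$

*for every $f\in\mathcal F$ and every representation $\pi$ of $A_{z'}$.*

*Proof.* We may assume that each $f\in\mathcal F$ is a sum of words whose letters are elements of $A$ or entries of $U$ or $U^*$. Represent $A_z$ faithfully on $H$. Choose unit vectors $\zeta_f$ with $\|f\zeta_f\|>\|f\|_z-\varepsilon$.

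Let $\Omega\subseteq H$ be the finite set consisting of each $\zeta_f$ and its images under all final segments of the words in $f$. Take the vectors of $H^n$ that have one coordinate in $\Omega$ and all others zero, together with their images under $U^*$. List this set as $\eta_1,\dots,\eta_m$. In Case I, $U$ permutes the list. Let $W$ be the span of the coordinates of all the $\eta_j$ and $U\eta_j$.

Take $T_k$ and $e_k$ from Lemma 6.1, and apply $T_k$ coordinatewise to vectors in $W^n$. Define $n\times(n+m)$ matrices over $A$ by

$$R_k=(|z|,\,T_k\eta_1,\dots,T_k\eta_m),\qquad R_k'=(z,\,T_kU\eta_1,\dots,T_kU\eta_m).$$

Put

$$z_k=R_k'R_k^*=z|z|+\sum_j(T_kU\eta_j)(T_k\eta_j)^*.$$

In Case I, $z_k$ is self-adjoint. In Case II, $d(z_k)\le d(z)+m\,d(e_k)<1$ for large $k$. After discarding finitely many terms, all the $z_k$ lie in $Z$.

Let $Q=\prod A_{z_k}/\bigoplus A_{z_k}$, which contains $\ell^\infty(A)/c_0(A)$. Write $T,e,R,R'$ for the classes of the sequences above. Write $\hat f$ for the image of $f$ under the natural map $F\to Q$. By (7),

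$$T(\eta)^*T(\zeta)=\langle\zeta,\eta\rangle e^2,\qquad\text{and}\qquad\sum a_i\zeta_i=0\ \Longrightarrow\ \sum a_iT(\zeta_i)=0, \tag{9}$$

for $a_i\in A$ and vectors in $W$. For the implication, multiply $\sum a_iT(\zeta_i)$ on the left by its adjoint.

Since $U$ is unitary and $|z|\eta_j=z^*U\eta_j$, (9) gives $R^*R=R'^*R'$. Hence $|R'R^*|=RR^*$, and the defining relations of the algebras $A_{z_k}$ give $\hat URR^*=R'R^*$.

Put $G=\hat UR-R'$, so that $GR^*=0$. Then $GR'^*R'G^*=GR^*RG^*=0$, so $GR'^*=0$ as well. Therefore $GG^*=0$, and $G=0$. Reading off the columns,

$$\hat U|z|=z,\qquad\hat U\,T\eta_j=TU\eta_j. \tag{10}$$

By the first identity, $F\to Q$ factors through $A_z$. Thus

$$\limsup_k\|f\|_{z_k}\le\|f\|_z. \tag{11}$$

By the second identity and the choice of the $\eta_j$, we have $\hat sT(\zeta)=T(s\zeta)$ whenever $\zeta\in\Omega$ and $s$ is an entry of $U$ or $U^*$. By (9), the same holds for $s\in A$ when $\zeta$ and $s\zeta$ lie in $\Omega$. Induction along the words gives $\hat f\,T(\zeta_f)=T(f\zeta_f)$.

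Every representation $\pi$ of $A_{z_k}$ is isometric on the simple algebra $A$. So

$$\|\pi(f)\|\,\|T_k(\zeta_f)\|\ \ge\ \|T_k(f\zeta_f)\|-\|fT_k(\zeta_f)-T_k(f\zeta_f)\|_{z_k}.$$

The right side does not depend on $\pi$ and tends to $\|f\zeta_f\|$, while $\|T_k(\zeta_f)\|\to1$. Together with (11), this shows that $z'=z_k$ works for large $k$. ∎

**Proposition 6.3.** *Let $z\in Z$ and $\delta>0$. There is a simple quotient $B$ of $F$ over which $z+\delta U$ is invertible, such that $A\subseteq B$ is conservative in Case I and $n$-conservative in Case II.*

*Proof.* Let $\mathcal N$ be the closure of $\{\|\cdot\|_{z'}:z'\in Z\}$ among the C\*-seminorms on $F$, under pointwise convergence. Since $F$ is separable, $\mathcal N$ is compact and metrizable. For $\nu\in\mathcal N$, let $F_\nu$ be the corresponding quotient of $F$. It is nonzero because $\nu(1)=1$, so it contains $A$.

If $\|\cdot\|_{z_k}\to\nu$, then $F_\nu$ embeds in $\prod A_{z_k}/\bigoplus A_{z_k}$, compatibly with $A$. By Lemma 2.2, Corollary 4.2 and Proposition 5.2, every inclusion $A\subseteq F_\nu$ is conservative in Case I and $n$-conservative in Case II.

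For $f\in F_+$, put

$$\mathcal N_f=\{\nu\in\mathcal N:\ \nu(f)<2,\text{ or }(f-1)_+\text{ is full in }F_\nu\}.$$

This set is open, because fullness means that $\nu\big(1-\sum a_i(f-1)_+b_i\big)<1$ for some finitely many $a_i,b_i\in F$.

It is also dense. A nonempty open subset of $\mathcal N$ contains some $\|\cdot\|_{z'}$, and we may suppose that $\|f\|_{z'}\ge2$. By Lemma 6.2, the open set contains some $\|\cdot\|_{z''}$ such that $(f-1)_+$ is nonzero in every representation of $A_{z''}$. This seminorm lies in $\mathcal N_f$.

The set of $\nu$ for which $z+\delta U$ is invertible over $F_\nu$ is open and contains $\|\cdot\|_z$. By Baire's theorem, it contains a $\nu$ that lies in $\mathcal N_f$ for all $f$ in a countable dense subset of $F_+$. Put $B=F_\nu$.

Let $J$ be a nonzero closed ideal of $B$. Choose $f$ in the countable set whose image is at distance less than $1$ from a positive element of $J$ of norm $3$. Then $\nu(f)>2$, so $(f-1)_+$ is full in $B$. Modulo $J$, the norm of $f$ is less than $1$, so $(f-1)_+\in J$. Hence $J=B$. ∎

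## 7. Proofs of the theorems

Recall that $\operatorname{sr}(A)\le m$ means that the left invertible columns are dense in $M_{m,1}(A)$. By Herman and Vaserstein [HV], this is equivalent to Bass's condition: whenever $a\in M_{m,1}(A)$, $b\in A$ and $\binom ab$ is left invertible, the affine family $a+Xb$ has a solution over $A$.

This family has target $1_m$. So if $A\subseteq B$ is $n$-conservative and $\operatorname{sr}(B)\le m<n$, then $\operatorname{sr}(A)\le m$. In other words,

$$A\subseteq B\text{ is }n\text{-conservative}\quad\Longrightarrow\quad\operatorname{sr}(B)\ge\min\{n,\operatorname{sr}(A)\}. \tag{12}$$

If $A$ is a matrix algebra, both theorems hold with $B=A$. We exclude this case.

### Proof of Theorem A

We construct separable algebras $A=B_0\subseteq B_1\subseteq\cdots$. At stage $j$ we are given a self-adjoint $h\in B_j$ and a number $\delta>0$. We choose a conservative inclusion $B_j\subseteq B_{j+1}$ such that $h$ is within $\delta$ of an invertible self-adjoint element of $B_{j+1}$. In general, take $B_{j+1}=B_j[h]$. If $A$ is simple, use Case I of Proposition 6.3 instead, so that $B_{j+1}$ is simple.

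As each algebra is constructed, fix a countable dense subset of its self-adjoint part. A diagonal enumeration ensures that every element of every such subset is treated at some stage, with every rational $\delta>0$.

Then $B=\overline{\bigcup B_j}$ is separable and has real rank zero. It is simple if $A$ is. By Lemma 2.2, **the inclusion $A\subseteq B$ is conservative**. Statement 3 is (C2), and statement 2 follows from (12).

For statement 1, apply (C1). We have $p\sim q$ exactly when some $qXp$ is invertible. A projection $p$ is infinite exactly when some $pXp$ is left invertible but not invertible. This proves the assertions about projections.

Finally, let $a,a'\in M_l(A)_+$ satisfy $a\precsim a'$ over $B$, and let $\varepsilon>0$. Choose $X$ over $B$ with $\|X^*a'X-a\|<\varepsilon/2$. Then $X^*a'X+(\varepsilon-a)_+\ge\varepsilon/2$, so $X$ is a solution of

$$w(X)=\begin{pmatrix}(a')^{1/2}X\\ (\varepsilon-a)_+^{1/2}\end{pmatrix}.$$

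By (C1), there are $Y$ over $A$ and $\theta>0$ with $Y^*a'Y+(\varepsilon-a)_+\ge\theta$. Multiplying on both sides by $(a-\varepsilon)_+^{1/2}$ shows that $(a-\varepsilon)_+\precsim a'$ over $A$. Since $\varepsilon$ is arbitrary, $a\precsim a'$ over $A$. ∎

### Proof of Theorem B

First, a simple $n$-conservative extension $C$ of $A$ is stably finite. Otherwise $1_m\oplus r\sim1_m$ over $C$ for some $m$ and some nonzero projection $r$. Then $1_m$ absorbs any finite number of copies of the full projection $r$, so $1_{m+1}\precsim1_m$ over $C$. By (S2), this contradicts stable finiteness of $A$.

Now repeat the construction used for Theorem A in the simple case, alternating its steps with steps of the following kind. We are given a column $a\in M_{n,1}(B_j)$ and $\delta>0$. If $a$ is left invertible, put $B_{j+1}=B_j$.

Otherwise $0$ lies in the spectrum of $|a|$. Choose a continuous function $\chi:[0,\infty)\to[0,1]$ that vanishes on $[0,\delta/2]$ and equals $1$ on $[\delta,\infty)$. Put $a'=a\chi(|a|)$. Then $\|a-a'\|\le\delta$, and $(a')^*a'$ is orthogonal to a nonzero positive element of $B_j$. So $d(a')<1$ for any dimension function $d$ on $B_j$.

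Apply Case II of Proposition 6.3 to $z=(a',0,\dots,0)\in M_n(B_j)$. It gives a simple separable $n$-conservative extension $B_{j+1}$, which is again stably finite. Over $B_{j+1}$, the first column of $z+\delta U$ is left invertible and lies within $2\delta$ of $a$.

Treat countable dense sets of columns in this way, again by diagonal enumeration. The limit $B$ is simple and separable, has real rank zero, and satisfies $\operatorname{sr}(B)\le n$. The inclusion $A\subseteq B$ is $n$-conservative. So $B$ is stably finite, and $\operatorname{sr}(B)=n$ by (12).

Let $p,q$ be projections over $A$ with $[p]\le[q]$ in $K_0(B)$. Then $p\oplus1_k\precsim q\oplus1_k$ over $B$ for some $k$. By (S2), $[p]\le[q]$ in $K_0(A)$. The order on $K_0(A)$ is antisymmetric because $A$ is stably finite, so the map is also injective. ∎

## 8. Proofs of the corollaries

### Proof of Corollary C

*Weak cancellation and separativity.* Complex vector bundles of rank $k$ over $S^5$ are classified by $\pi_4(U(k))$. This group is $\mathbb Z/2$ for $k=2$ and is zero for $k\ge3$. Choose projections $p,q$ in $A=M_l(C(S^5))$, for some $l$, that represent the two bundles of rank two. They are full and inequivalent, and

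$$p\oplus p\sim p\oplus q\sim q\oplus q.$$

All of this remains true in the algebra $B$ of Theorem A. Thus $B$ is not separative and does not have weak cancellation. It is an exchange ring by [AGOP, Theorem 7.2].

*Good index theory.* A C\*-algebra $K$ has good index theory if, whenever $K$ is an ideal of a unital C\*-algebra $E$, every unitary of $E/K$ with index zero in $K_0(K)$ lifts to a unitary of $E$.

Let $A=C(D^5,M_2)$, where $D^5$ is the closed unit ball of $\mathbb R^5$, and let $g(x)=1-|x|$. Let $B$ be the conservative extension constructed in the proof of Theorem A. The hereditary subalgebra $K=\overline{gBg}$ has real rank zero [BP1].

Since $g$ is central in $A$, the algebra $K$ is an ideal of $E=A+K$. Also $A\cap K=\overline{gAg}$, so $E/K\cong C(S^4,M_2)$. Let $u:S^4\to U(2)$ be a map that is not null-homotopic. Its index is zero because $K_1(E/K)=0$.

Choose $a\in A$ extending $u$. If $u$ lifted to a unitary of $E$, the affine family $a+Xg$ would have a solution over $B$, and hence over $A$. That would extend $u$ to a continuous map $D^5\to GL_2(\mathbb C)$, which is impossible. ∎

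### Proof of Corollary D

(a) Rørdam [R1] constructed a simple separable unital C\*-algebra that is finite but not stably finite. Let $A$ be the largest finite matrix algebra over it, so that $M_2(A)$ is infinite. Theorem A gives a simple finite $B$ of real rank zero with $M_2(B)$ infinite.

Choose a nonzero projection $r$ over $B$ with $1_2\oplus r\sim1_2$. Then $p=1$ and $q=1\oplus r$ satisfy $p\oplus p\sim p\oplus q\sim q\oplus q$. They are inequivalent because $B$ is finite.

(b) For each $n\in\{2,3,\dots,\infty\}$, Villadsen [V2] constructed a simple separable unital AH algebra of stable rank $n$. These algebras are stably finite. Apply Theorem B if $n$ is finite, and Theorem A if $n=\infty$.

(c) Villadsen [V1] constructed a simple separable unital AH algebra $A$ with a class $x\in K_0(A)$ such that $x\not\ge0$ but $kx>0$ for some $k\ge2$. Apply Theorem B with $n=1$. The image of $x$ in $K_0(B)$ has the same two properties. Write it as $[q]-[p]$. Then $\tau(p)<\tau(q)$ for every normalized quasitrace $\tau$ on the simple algebra $B$, but $p\not\precsim q$.

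(d) Villadsen [V3] constructed a simple separable unital AH algebra $A$ for which $U(A)\to K_1(A)$ is not surjective. Apply statements 3 and 4 of Theorem A. (For a counterexample to Zhang's conjecture without simplicity, $A=C(S^3)$ suffices.) ∎
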